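\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conventions}{Notation and Conventions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\title{Unrealizable thickenings of Morava $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

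\begin{abstract}
A.~Baker and S.~W\"uthrich have realized the rings $E(n)_*/I_n^s$ by spectra. We determine when every infinitesimal thickening $E(n)_*/J$ of $K(n)_*$ can be realized by a module spectrum. This is possible if $n\le 2p$. If $n>2p$, some thickening is not the homotopy of any $MU$-module spectrum, even up to homotopy. It follows that at every prime there are graded formal group laws which belong to no complex oriented ring spectrum, commutative or not. We also give explicit examples.
\end{abstract}

\maketitle

\section{Introduction}

A complex oriented ring spectrum is a map of ring spectra $MU\to F$. If $F_*$ is commutative, the induced map $MU_*\to F_*$ classifies a graded formal group law, by Quillen's theorem. It is an old question which formal group laws arise in this way. There are two general constructions. One is Landweber's exact functor theorem \cite{landweber}. The other is the formation of quotients by regular sequences, which goes back to Baas and Sullivan \cite{baas} and was refined in \cite{ekmm,str,str2}. They produce the Johnson--Wilson theories $E(n)$ and the Morava $K$-theories $K(n)$, with
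\[
E(n)_*=\Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}],\qquad K(n)_*=E(n)_*/I_n,
\]
where $I_n=(p,v_1,\dots,v_{n-1})$. The familiar negative results concern commutativity. For instance, $K(n)$ has no homotopy commutative product at $p=2$ \cite{wurgler}. We know of no earlier example of a formal group law for which the spectrum itself fails to exist.

Our point of departure is a family covered by neither construction. Baker \cite{baker} realized the rings $E(n)_*/I_n^s$ by $E(n)$-modules, and W\"uthrich \cite{wu} realized them by $MU$-algebras, along with quotients by powers of other regular ideals. Later work \cite{hw,burklund} has put products on iterated cofibres in great generality, but does not produce a spectrum from an arbitrary ideal.

Here we consider all the ideals at once. By a \emph{thickening} of $K(n)_*$ we mean a ring $E(n)_*/J$, where $J\subseteq I_n$ is a homogeneous ideal containing a power of $I_n$.

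\begin{thm}\label{main}
For a prime $p$ and a height $n\ge1$, the following are equivalent.
\begin{enumerate}
\item[(i)] $n\le 2p$.
\item[(ii)] Every thickening of $K(n)_*$ is the homotopy of a strict $E(n)$-module.
\item[(iii)] Every thickening of $K(n)_*$ is, as an $MU_*$-module, the homotopy of an $MU$-module up to homotopy.
\end{enumerate}
\end{thm}

For $n<2p$, statement (ii) is standard obstruction theory. For $n<2p-2$, the homotopy category of $E(n)$-modules is even equivalent to the derived category of $E(n)_*$ \cite{pp}. The new assertions are the case $n=2p$ and the failure for all larger $n$. The failure rules out any such equivalence compatible with homotopy groups. It also shows that the realization problem for formal group laws is not always solvable.

\begin{cor}\label{fgl}
For every prime $p$, there is a graded $p$-typical formal group law which is not the formal group law of any complex oriented ring spectrum. Its ring of definition can be taken to be any of the following:
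\begin{enumerate}
\item[(a)] a thickening of $K(2p+1)_*$;
\item[(b)] a quotient of the Lazard ring $MU_*$;
\item[(c)] an integral domain of characteristic zero, finitely generated over $\Z_{(p)}$.
\end{enumerate}
\end{cor}

The ideal in Theorem \ref{main} is extracted from a class in algebraic $K$-theory, and we do not have generators for it. At a larger height we can write down an example. Put $e_i=(p^i-1)/(p-1)$.

\begin{thm}\label{explicit}
Let $n=12p-4$ and
\[
B=\F_p[u_1,\dots,u_{n-1}]/(u_1^2,\ u_2^p,\dots,u_{n-1}^p,\ g_1,\dots,g_{2p-1}),
\]
where $g_i=u_{6i-4}u_{6i-3}+u_{6i-2}u_{6i-1}+u_{6i}u_{6i+1}$. Give $B[w^{\pm1}]$, with $|w|=2p-2$, the $p$-typical formal group law with $v_i=u_iw^{e_i}$ for $i<n$, $v_n=w^{e_n}$ and $v_i=0$ for $i>n$. Then $B[w^{\pm1}]$ is not the homotopy of any $MU$-module up to homotopy.
\end{thm}

For $p=2$, this is a formal group law of height $20$ over a finite ring which is carried by no even periodic ring spectrum. If one asks for a strictly associative product, realization already fails at height one, at every odd prime (Proposition \ref{strict}).

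The obstruction that we use is a class $\kappa$ of degree $2p$ in topological Hochschild cohomology. Such universal obstruction classes are due to Benson, Krause and Schwede \cite{bks} in algebra and to Sagave \cite{sagave} for sparse ring spectra. The difficulty is to find a module on which $\kappa$ acts non-trivially, since it acts trivially on all quotients by powers of regular ideals. We pair $\kappa$ with first order deformations of modules. This gives an additive invariant of perfect complexes over the dual numbers, which can be evaluated on classes from higher $K$-theory. The use of $K$-theory with supports to find unusual modules of finite length is borrowed from Roberts and Srinivas \cite{rs}, and the passage to cyclic modules from Smoke \cite{smoke}. Theorem \ref{explicit} does not need $K$-theory. It rests on a Cartan formula and on Koblitz's example of a ring without divided powers \cite[\S3]{bo}, which does not lift modulo $p^2$ \cite{zd}.

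Two questions are left open. For $n\le2p$ we construct module spectra, and do not decide which of them have products. For odd $p$ our examples are concentrated in degrees divisible by $2p-2$, and we make no claim about their $2$-periodic extensions.

Section \ref{s:obs} defines $\kappa$, and Section \ref{s:homotopy} shows that it obstructs modules up to homotopy as well as strict ones. Section \ref{s:small} treats the heights $n\le 2p$. We construct the additive invariant in Section \ref{s:K} and use it in Section \ref{s:large} to finish the proofs of Theorem \ref{main} and Corollary \ref{fgl}. Section \ref{s:explicit} proves Theorem \ref{explicit} and depends only on Sections \ref{s:obs} and \ref{s:homotopy}.

\begin{conventions}
We fix $p$ and put $q=2p-2$, so that the Hazewinkel generator $v_i$ has degree $qe_i$. A graded group is \emph{sparse} if it is concentrated in degrees divisible by $q$. We view $BP_*$-modules as $MU_*$-modules along Quillen's map $MU_*\to BP_*$.

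Ring spectra and modules \emph{up to homotopy} are monoids and modules in the stable homotopy category. Otherwise, $\Sph$-algebras and their modules are strict \cite{ekmm}, and smash products are derived. We fix an $\Sph$-algebra structure on the ring spectrum $E(n)$. Ordinary rings and modules are identified with their Eilenberg--Mac\,Lane spectra. An $S$-bimodule is a module over $S\wedge S^{\mathrm{op}}$, with the smash product taken over $\Sph$.

An element of $\THH^m(S,N)$ is a map of bimodules $\theta\colon S\to\Sigma^mN$. We write $\theta|_{S'}$ for its restriction along a map $S'\to S$. Smashing $\theta$ with an $S$-module $M$ gives
\[
\theta_M\colon M\lra\Sigma^mN\wedge_SM.
\]
This is natural in $M$, so its vanishing passes to retracts. If $S$ is commutative and $N$ is an $S$-module, viewed as a symmetric bimodule, then $\theta$ is adjoint to an $S$-linear map $\hat\theta\colon\THH(S)\to\Sigma^mN$. We use B\"okstedt's calculations \cite{bok}: $\THH_*(\F_p)=\F_p[\sigma]$ with $|\sigma|=2$, while $\THH_{2i-1}(\Z)=\Z/i$ and $\THH_{2i}(\Z)=0$ for $i>0$.
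\end{conventions}

\section{The first obstruction to realization}\label{s:obs}

Let $T$ be an $\Sph$-algebra whose homotopy is sparse and contains a unit $w$ of degree $q$. Let $t$ be its connective cover. Multiplication by $w$ gives a cofibre sequence of right $t$-modules
\begin{equation}\label{wseq}
\Sigma^qt\xrightarrow{\ w\ }t\lra T_0\xrightarrow{\ \rho\ }\Sigma^{q+1}t.
\end{equation}
Thus $T_0\wedge_tY$ is the cofibre of $w$ on $Y$, for any left $t$-module $Y$. In particular, the $T_0$-bimodule $T_0\wedge_tT_0$ has two homotopy groups: $T_0$ in degree $0$ and $\Tor_1^{t_*}(T_0,T_0)=T_q$ in degree $q+1$.

\begin{defn}
The class $\kappa\in\THH^{2p}(T_0,T_q)$ is defined by the Postnikov sequence of bimodules
\begin{equation}\label{post}
\Sigma^{q+1}T_q\lra T_0\wedge_tT_0\lra T_0\xrightarrow{\ \kappa\ }\Sigma^{2p}T_q.
\end{equation}
\end{defn}

For an ordinary $T_0$-module $M$, we obtain $\kappa_M\in\Ext^{2p}_{T_0}(M,T_q\otimes_{T_0}M)$. The next statement is a version of the obstruction theory of \cite{bks,sagave}. We include its short proof.

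\begin{prop}\label{obstruction}
If there is a $T$-module with homotopy $T_*\otimes_{T_0}M$, then $\kappa_M=0$. The converse holds if $M$ has projective dimension less than $4p-2$.
\end{prop}

\begin{proof}
The connective cover $Y$ of such a module satisfies $T_0\wedge_tY\simeq M$. So $M$ is in the image of the left adjoint $T_0\wedge_t-$, and the counit $T_0\wedge_tM\to M$ has a section. By \eqref{post}, this means that $\kappa_M=0$.

For the converse, we construct a tower of $t$-modules $Y_j$, starting with $Y_0=M$. The homotopy of $Y_j$ will lie in degrees $0,q,\dots,jq$. That of $T_0\wedge_tY_j$ will consist of $M$ in degree $0$ and one further module $M_j$ in degree $d_j=(j+1)q+1$.

Given $Y_j$, the $k$-invariant of the $T_0$-module $T_0\wedge_tY_j$ lies in $\Ext^{d_j+1}_{T_0}(M,M_j)$. For $j=0$ it is $\kappa_M=0$. For $j>0$ it vanishes because $d_j+1\ge4p-2$. So there is a map $T_0\wedge_tY_j\to\Sigma^{d_j}M_j$ which is bijective on $\pi_{d_j}$. Let $Y_{j+1}$ be the fibre of its adjoint $g\colon Y_j\to\Sigma^{d_j}M_j$. The map $T_0\wedge_tg$ is bijective on $\pi_{d_j}$, and its target has homotopy only in degrees $d_j$ and $d_j+q+1$. Hence $Y_{j+1}$ has the required properties.

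The limit $Y$ of the tower satisfies $T_0\wedge_tY\simeq M$, so $\pi_*Y=t_*\otimes_{T_0}M$. The module we want is $T\wedge_tY$.
\end{proof}

When $T_*$ is commutative, we use $w$ to identify the bimodule $T_q$ with $T_0$. Note that $\THH^{2p}(\Z,N)=\Ext^1_\Z(\Z/p,N)=N/p$ for every abelian group $N$.

\begin{lem}\label{restrict}
There is a generator $\kappa_0$ of $\THH^{2p}(\Z,\Z)\cong\Z/p$ with the following property. If $T_*$ is commutative and $BP\to T$ is a map of ring spectra sending $v_1$ to $bw$, then $\kappa|_\Z=b\kappa_0$.
\end{lem}

\begin{proof}
For a ring $S$, let $D_S$ be the fibre of $S\wedge S\to S$, and let $d\colon S\to D_S$ be the map of spectra lifting $1\wedge\eta-\eta\wedge1$. For a discrete bimodule $N$, the group $\THH^{2p}(S,N)$ consists of the bimodule maps $D_S\to\Sigma^{q+1}N$. Composition with $d$ defines a natural forgetful map
\[
V\colon\THH^{2p}(S,N)\lra H^{q+1}(HS;N),
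\]
as in \cite[\S3]{wu}.

The class $\kappa$ corresponds to the map induced by $T_0\wedge T_0\to T_0\wedge_tT_0$ on the fibres over $T_0$. The first map of \eqref{post} has the retraction $\rho\wedge1$. This retraction vanishes on $\eta\wedge1$. Its composite with $1\wedge\eta$ is $T_0\to\Sigma^{q+1}t\to\Sigma^{q+1}T_0$. Therefore $V(\kappa)$ is the first $k$-invariant of the spectrum $t$.

The first $k$-invariant of $BP$ is a generator $k_0$ of the $p$-torsion $\Z/p$ of $H^{q+1}(H\Z;\Z)$, a unit multiple of $\beta\mathcal P^1$. By naturality of $k$-invariants, $V(\kappa|_\Z)=bk_0$. The map $N/p\to H^{q+1}(H\Z;N)$ given by $x\mapsto xk_0$ is injective, by the universal coefficient theorem. The case $T=E(1)$, $b=1$ therefore shows that $V$ is non-zero on $\THH^{2p}(\Z,\Z)$. Choose $\kappa_0$ with $V(\kappa_0)=k_0$. The statement follows from the same injectivity.
\end{proof}

\section{Module spectra up to homotopy}\label{s:homotopy}

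Let $n\ge2$ and $A=\Z_p[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\fm$. The Lubin--Tate spectrum of the Honda formal group of height $n$ over $\F_p$ is a commutative $\Sph$-algebra with an action of $\mu_{p-1}\subset\Z_p^\times$ \cite{gh}. Let $R$ be its homotopy fixed point spectrum. Then $R_*=A[w^{\pm1}]$ with $|w|=q$. There is a Landweber exact orientation $BP\to R$ with $v_i\mapsto u_iw^{e_i}$ for $i<n$, $v_n\mapsto w^{e_n}$ and $v_i\mapsto0$ for $i>n$. Unless we say otherwise, $\kappa\in\THH^{2p}(A,A)$ is now the class associated to $T=R$. By Lemma \ref{restrict},
\begin{equation}\label{u1}
\kappa|_\Z=u_1\kappa_0.
\end{equation}

For a sparse $BP_*$-module $N$, define the $A$-module
\[
\Phi(N)=(R_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}N)_0.
\]
The functor $\Phi$ is exact, because $R$ is Landweber exact. Moreover $\Phi(\Sigma^qN)\cong\Phi(N)$.

\begin{prop}\label{homotopy}
If $N$ is the homotopy of an $MU$-module up to homotopy, then $\kappa_{\Phi(N)}=0$.
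\end{prop}

\begin{proof}
Let $F$ be such a module. The natural pairing $\pi_*(Y\wedge MU)\otimes_{MU_*}N\to\pi_*(Y\wedge F)$ is bijective if $Y$ is connective with even cells, by induction over the skeleta. For $Y=MU$, it identifies the left $MU_*$-module $MU_*F$ with $MU_*MU\otimes_{MU_*}N$. By Landweber exactness,
\[
\pi_*(R\wedge F)\cong R_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}N\cong R_*\otimes_A\Phi(N).
\]
As $R\wedge F$ is a strict $R$-module, Proposition \ref{obstruction} applies.
\end{proof}

\begin{lem}\label{retract}
If an ideal $\fb\subset A$ contains some $\fm^k$, then $A/\fb$ is a retract of the $A$-module $\Phi(R_*/\fb R_*)$.
\end{lem}

\begin{proof}
The commutative ring $\Gamma=\Phi(R_*/\fm^kR_*)$ has two units $\eta_L,\eta_R\colon A\to\Gamma$ and a counit $\Gamma\to A/\fm^k$. Let $\mathfrak i$ be the kernel of the counit. As $I_n$ is invariant, $\eta_L(\fm)$ and $\eta_R(\fm)$ generate the same ideal. Hence $\fm^k\Gamma=0$ and $\Gamma=A/\fm^k\oplus\mathfrak i$.

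The ring $\Gamma/\fm\Gamma$ is generated by $s=\eta_R(w)/w$ and the elements $\tau_i=t_i/w^{e_i}$. They satisfy $s^{e_n}=1$ and $\tau_i^{p^n}=\tau_i$, by the relations in the Morava stabilizer algebra \cite[\S6.1]{ravenel}. So $x^{p^n}=x$ for all $x\in\Gamma/\fm\Gamma$, and the ideal $\mathfrak i/\fm\mathfrak i$ is generated by idempotents. These lift to idempotents of $\Gamma$. The lifts lie in $\mathfrak i$ and generate it, because $\fm$ acts nilpotently.

Consequently there is an element $g\in1+\mathfrak i$ which annihilates the finitely many elements $\eta_L(u_i)-\eta_R(u_i)$. Then $g\eta_L(a)=g\eta_R(a)$ for all $a\in A$. Thus $a\mapsto g\eta_L(a)$ defines a section of the counit $\Phi(R_*/\fb R_*)=\Gamma/\eta_R(\fb)\Gamma\to A/\fb$.
\end{proof}

\begin{cor}\label{criterion}
If $\fb$ contains a power of $\fm$ and $\kappa_{A/\fb}\ne0$, then $R_*/\fb R_*$ is not the homotopy of an $MU$-module up to homotopy. \qed
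\end{cor}

\section{Realizing the thickenings of height at most $2p$}\label{s:small}

\begin{prop}\label{small}
If $n\le2p$, every thickening of $K(n)_*$ is the homotopy of a strict $E(n)$-module.
\end{prop}

\begin{proof}
Write $\Lambda=E(n)_*$. The free module $G=\bigvee_{0\le j<e_n}\Sigma^{jq}E(n)$ satisfies $\Sigma^qG\simeq G$. So the opposite $T$ of its endomorphism algebra is as in Section \ref{s:obs}. By Morita theory \cite{ss}, $T$-modules are equivalent to $E(n)$-modules. Likewise, $T_0$-modules are equivalent to sparse $\Lambda$-modules, and $T_q\otimes_{T_0}-$ corresponds to $M_*\mapsto M_{*+q}$. We thus obtain natural classes $\kappa_M\in\Ext_\Lambda^{2p}(M,M)$ which raise the internal degree by $q$.

A thickening $B=\Lambda/J$ has a finite filtration with quotients shifts of $K(n)_*$. So it has projective dimension at most $n<4p-2$. By Proposition \ref{obstruction}, it suffices to show that $\kappa_B=0$. This is clear if $n<2p$.

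Let $n=2p$, and put $H=\Lambda/(p^\infty,v_1^\infty,\dots,v_{n-1}^\infty)$. This is the only non-zero local cohomology group of $\Lambda$ at $I_n$. As $\Ext^n_\Lambda(B,-)$ is right exact and annihilated by $J$, we have
\[
\Ext_\Lambda^n(B,B)\cong\Ext^n_\Lambda(B,\Lambda)\cong\Hom_\Lambda(B,H)\subseteq H.
\]
So $\kappa_B$ is an element of $H$ of degree $q$.

We argue by induction on the length of $B$. A homogeneous element $b\in I_n$ acts nilpotently on $B$. Hence multiplication by $b$ factors as
\[
B\xrightarrow{\ g\ }B'\xrightarrow{\ h\ }B,
\]
where $g$ is the projection onto a quotient of smaller length, possibly zero. By naturality and induction, $b\kappa_B=h_*g_*\kappa_B=h_*g^*\kappa_{B'}=0$.

Thus $\kappa_B$ is annihilated by $I_n$, and is a $K(n)_*$-multiple of $1/(pv_1\cdots v_{n-1})$. If it were non-zero, comparison of degrees would show that $e_n$ divides $1+e_1+\dots+e_{n-1}$. This is impossible, because $e_1+\dots+e_{n-1}<2e_{n-1}\le e_n-1$.
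\end{proof}

\section{Topological Hochschild cohomology and $K$-theory with supports}\label{s:K}

\subsection{An additive invariant}
Let $S$ be a commutative ring and $f=(f_1,\dots,f_k)$ a sequence in $S$. For $U\subseteq\{1,\dots,k\}$, a subscript $U$ denotes inversion of the $f_i$ with $i\in U$. Let $K(S;f)$ be the total fibre of the cube $U\mapsto K(S_U)$ of non-connective $K$-theory spectra. By the localization theorem of Thomason and Trobaugh \cite{tt}, it is the $K$-theory of the category $\mathcal P(S;f)$ of perfect complexes which become acyclic on inverting any $f_i$.

For an $S$-module $N$, the total fibre of $U\mapsto N_U$ has the local cohomology $H_f^j(N)$ as its homotopy group in degree $-j$. If $f$ is regular on $N$, then $x\mapsto x/(f_1\cdots f_k)$ embeds $N/(f)N$ in $H^k_f(N)$.

Let $\theta\in\THH^m(S,N)$. The topological Dennis trace \cite{bm} gives maps of cubes
\[
K(S_U)\lra\THH(S_U)\simeq\THH(S)_U\xrightarrow{\ \hat\theta\ }\Sigma^mN_U.
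\]
On total fibres, they induce homomorphisms
\[
\chi_\theta\colon K_i(S;f)\lra H_f^{m-i}(N).
\]
By construction, these are natural in $S$, natural for maps of $N$ in the derived category, and compatible with forgetting supports. They also commute with the iterated boundary maps
\begin{equation}\label{boundary}
\begin{aligned}
\delta&\colon K_{i+k-1}(S[1/f_2\cdots f_k];f_1)\lra K_i(S;f),\\
\delta&\colon H^j_{f_1}(N[1/f_2\cdots f_k])\lra H_f^{j+k-1}(N),
\end{aligned}
\end{equation}
which come from the last edge of the cube.

\begin{lem}\label{vanish}
If $C\in\mathcal P(S;f)$ and $\theta_C=0$, then $\chi_\theta[C]=0$.
\end{lem}

\begin{proof}
Write $\mathcal P=\mathcal P(S;f)$. For an $S$-bimodule $L$, let $\THH(\mathcal P;L)$ be the cyclic bar construction of the spectral category $\mathcal P$ with coefficients in $F_S(-,L\wedge_S-)$. The same construction on all perfect $S_U$-complexes gives $\THH(S;L)_U$, by Morita invariance \cite{bm}. The objects of $\mathcal P$ become zero for $U\ne\emptyset$. So we obtain maps
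\[
F_S(C,L\wedge_SC)\lra\THH(\mathcal P;L)\lra\operatorname{tfib}_U\THH(S;L)_U,
\]
natural in $L$, of which the first is an inclusion of zero-simplices. For $L=S$, the Dennis trace of $[C]$ is the image of the identity of $C$. By naturality for $\theta\colon S\to\Sigma^mN$, the element $\chi_\theta[C]$ is the image of $\theta_C$ under a homomorphism.
\end{proof}

\subsection{First order deformations}
Write $S[\eps]$ for the dual numbers. The derivation $S[\eps]\to S$ given by $a+b\eps\mapsto b$ defines a class $\partial\in\THH^1(S[\eps],S)$. For $\theta\in\THH^m(S,N)$, let $\theta'\in\THH^{m+1}(S[\eps],N)$ be the composite
\[
S[\eps]\xrightarrow{\ \partial\ }\Sigma S\xrightarrow{\ \Sigma\theta\ }\Sigma^{m+1}N.
\]

\begin{lem}\label{deform}
Let $\tilde C\in\mathcal P(S[\eps];f)$ and $C=S\wedge_{S[\eps]}\tilde C$. Then $\chi_{\theta'}[\tilde C]=0$ if $\theta_C=0$, and also if $\tilde C$ is extended from $S$.
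\end{lem}

\begin{proof}
The map $\theta'_{\tilde C}$ factors through $\Sigma\theta_C$, so the first case follows from Lemma \ref{vanish}. The second follows from naturality in $S$, as $\partial|_S=0$.
\end{proof}

\begin{prop}\label{integral}
There is a class $z\in K_{2p}(\Z[\eps];p)$ with
\[
\chi_{\kappa_0'}(z)=1/p\in H^1_p(\Z)=\Z[1/p]/\Z.
\]
\end{prop}

\begin{proof}
The trace $K_{2p-1}(\Z)\to\THH_{2p-1}(\Z)=\Z/p$ is surjective for every prime $p$, by a theorem of B\"okstedt \cite{rognes}. Choose $\lambda\in K_{2p-1}(\Z)$ whose trace is a generator $\lambda_1$. Let
\[
z_0=\lambda\cdot\{1+\eps\}\in K_{2p}(\Z[\eps]).
\]
The image of $z_0$ over $\Z[1/p]$ lies in the relative group $K_{2p}(\Z[1/p][\eps],(\eps))$. This group is a $\Z[1/p]$-module \cite{weibel}. By Goodwillie's theorem \cite{goodwillie}, its rationalization is $HC_{2p-1}(\mathbb Q[\eps],(\eps))$, which is zero. So for some integer $r$ prime to $p$, the class $rz_0$ lifts to a class $z_1\in K_{2p}(\Z[\eps];p)$.

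The class $\kappa_0$ is the Bockstein of a class $\bar\kappa\in\THH^{2p-1}(\Z,\Z/p)$ which is non-zero on $\lambda_1$. Hence $\chi_{\kappa_0'}(z_1)$ is the image of $\chi_{\bar\kappa'}(z_1)$ under the injection $\Z/p=H^0_p(\Z/p)\to H^1_p(\Z)$. Forgetting supports, we see that $\chi_{\bar\kappa'}(z_1)$ is the value of $\bar\kappa'$ on the trace of $rz_0$. The trace is multiplicative \cite{bgt} and sends a unit to its logarithmic differential. So the trace of $z_0$ is $\pm\lambda_1\cdot(d\eps-\eps\,d\eps)$.

Now $\Z[\eps]=\Z\wedge\Sph[\eps]$, where $\Sph[\eps]=\Sph\vee\Sph$ is the trivial square zero extension, and $\partial$ is already defined over $\Sph$. Therefore $\bar\kappa'$ is the external product $\bar\kappa\wedge\partial$, evaluated on
\[
\THH(\Z[\eps])\simeq\THH(\Z)\wedge\THH(\Sph[\eps]).
\]
The classes $d\eps$ and $\eps\,d\eps$ come from the second factor, and $\partial$ takes the values $\pm1$ and $0$ on them. So $\chi_{\bar\kappa'}(z_1)\ne0$, and we take for $z$ a suitable multiple of $z_1$.
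\end{proof}

\section{Constructing an unrealizable thickening}\label{s:large}

Let $P=\Z[y_1,\dots,y_{2p}]$. Write $f=(p,y_1,\dots,y_{2p})$ and $y=y_1\cdots y_{2p}$. Consider the ring homomorphism
\[
\phi\colon\Z[\eps]\lra P[1/y][\eps],\qquad\eps\longmapsto\eps/y.
\]
With $z$ from Proposition \ref{integral} and $\delta$ from \eqref{boundary}, define
\[
c=\delta(\phi_*z)\in K_0(P[\eps];f).
\]

\begin{lem}\label{value}
Let $P\to A$ be a ring homomorphism and $c_A\in K_0(A[\eps];f)$ the image of $c$. Then
\[
\chi_{\kappa'}(c_A)=\pm\frac{u_1}{py_1\cdots y_{2p}}\in H_f^{2p+1}(A).
\]
\end{lem}

\begin{proof}
Invert $y$ and restrict $\kappa'$ along $\phi\colon\Z[\eps]\to A[1/y][\eps]$. The derivation $\partial$ restricts to the derivation with $\eps\mapsto1/y$. Its class is the composite
\[
\Z[\eps]\xrightarrow{\ \partial\ }\Sigma\Z\lra\Sigma A[1/y]\xrightarrow{\ 1/y\ }\Sigma A[1/y].
\]
The bimodule map $\kappa$ commutes with multiplication by $1/y$. So \eqref{u1} shows that $\kappa'$ restricts to $(u_1/y)\kappa_0'$. Hence $\chi_{\kappa'}(\phi_*z)=u_1/(py)$ in $H^1_p(A[1/y])$. Now apply $\delta$.
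\end{proof}

Let $\fa_N=(p^N,y_1^N,\dots,y_{2p}^N)\subset P$ and $L_N=(P/\fa_N)[\eps]$. We write $\equiv$ for congruence in $K_0(P[\eps];f)$ modulo the subgroup generated by the classes $[L_N]$. The next lemma combines arguments from \cite{rs} and \cite{smoke}.

\begin{lem}\label{cyclic}
There is an object $\tilde C\in\mathcal P(P[\eps];f)$ with $[\tilde C]\equiv c$ and $P\wedge_{P[\eps]}\tilde C\simeq P/J_0$, where $J_0$ is an ideal satisfying $\fa_N^{s+1}\subseteq J_0\subseteq\fa_N^s$ for some $N,s\ge1$.
\end{lem}

\begin{proof}
Put $S=P[\eps]$. Represent $c$ by a complex $C$, with homology in degrees $a,\dots,b$. As $f$ is regular and $C$ is supported on its zero locus, $C$ is the colimit of the complexes $F_S(L_N,C)$. So every map $\Sigma^aS\to C$ factors through some $\Sigma^aL_N$. We can therefore find a map $\Sigma^aL_N^{\oplus r}\to C$ which is surjective on $H_a$. If $a<b$, its cofibre has homology in degrees $a+1,\dots,b$.

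Repeating this, we find $c\equiv\pm[M]$ for a module $M$ of finite length and finite projective dimension. We can arrange that the sign is positive, by passing to the kernel of a surjection $L_N^{\oplus r}\to M$ if necessary.

Choose $N$ such that $\fa=\fa_N$ annihilates $M$. The module $\fa^sS/\fa^{s+1}S$ is free over $L_N$ of rank greater than $s$. For large $s$, it therefore surjects onto $M$. Write the kernel as $\tilde J/\fa^{s+1}S$, and put $\tilde C=S/\tilde J$. There is an exact sequence
\[
0\lra M\lra\tilde C\lra S/\fa^sS\lra0,
\]
whose last term is filtered by copies of $L_N$. So $\tilde C$ is perfect and $[\tilde C]\equiv c$.

The groups $\Tor_i^S(P,\tilde C)$ for $i>0$ are all isomorphic to the homology of $\eps$ on $\tilde C$. As $\tilde C$ is perfect, they vanish. Hence $P\wedge_S\tilde C\simeq P/J_0$, where $J_0$ is the image of $\tilde J$ in $P$.
\end{proof}

\begin{prop}\label{nonzero}
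Let $P\to A$ send $f$ to a regular sequence with $u_1\notin(f)A$. Then $\kappa_{A/J_0A}\ne0$.
\end{prop}

\begin{proof}
Let $\tilde C_A=A[\eps]\wedge_{P[\eps]}\tilde C$. By Lemma \ref{deform}, $\chi_{\kappa'}$ vanishes on the images of the $L_N$. So Lemma \ref{value} gives $\chi_{\kappa'}[\tilde C_A]=\pm u_1/(py)$. This is non-zero by the hypotheses. By Lemma \ref{deform} again, $\kappa$ acts non-trivially on $A\wedge_{A[\eps]}\tilde C_A\simeq A\wedge_PP/J_0$. This complex is $A/J_0A$, because $f$ is regular on $A$ and $P/J_0$ is filtered by copies of $P/(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{small} shows that (i) implies (ii), and (ii) clearly implies (iii). Assume that $n>2p$. Map $P$ to $E(n)_0$ by
\[
y_i\longmapsto v_i^{e_n}v_n^{-e_i}.
\]
The image of $y_i$ in $A$ is $u_i^{e_n}$. As $e_n>1$, Proposition \ref{nonzero} shows that $\kappa_M\ne0$ for $M=A/J_0A$.

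The modules $M_k=M/(u_{2p+1}^k,\dots,u_{n-1}^k)M$ are finite, with inverse limit $M$. (If $n=2p+1$, then $M_k=M$.) A finite free resolution of $M$ shows that $\Ext_A^{2p}(M,M)$ is the inverse limit of the groups $\Ext_A^{2p}(M,M_k)$. So $\kappa_M$ has non-zero image for some $k$. By naturality, $\kappa_{M_k}\ne0$. Put
\begin{equation}\label{J}
J=J_0E(n)_*+(v_{2p+1}^k,\dots,v_{n-1}^k).
\end{equation}
Then $E(n)_*/J$ is a thickening of $K(n)_*$, and
\begin{equation}\label{sum}
M_k[w^{\pm1}]=R_*/JR_*\cong\bigoplus_{0\le j<e_n}\Sigma^{jq}E(n)_*/J
\end{equation}
as $MU_*$-modules. If $E(n)_*/J$ were the homotopy of an $MU$-module up to homotopy, a wedge of its suspensions would realize \eqref{sum}. This contradicts Corollary \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fgl}]
A complex oriented ring spectrum is an $MU$-module up to homotopy. Let $n=2p+1$, let $J$ be as in \eqref{J}, and put $B=E(n)_*/J$. This ring gives (a). By \eqref{sum} and Lemma \ref{retract}, the finite module $M$ above is a retract of $\Phi(B)^{\oplus e_n}$. In particular, $\kappa_{\Phi(B)}\ne0$.

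For (b), let $B'$ be the image of $MU_*$ in $B$. It is also the image of $BP_*$, and $B'[v_n^{-1}]=B$. The element $\eta_R(v_n)$ acts invertibly on $R_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}B'$, because it agrees with $v_n$ modulo the nilpotent ideal generated by $I_n$. So $\Phi(B')=\Phi(B)$, and Proposition \ref{homotopy} applies.

For (c), take the subring $E(n)_*\oplus J\sqrt p$ of $E(n)_*[\sqrt p]$. If it were realizable, Proposition \ref{homotopy} would give $\kappa_{\Phi(J)}=0$. Consider the exact sequence
\[
0\lra\Phi(J)\lra\Phi(E(n)_*)\lra\Phi(B)\lra0.
\]
Its middle term is flat over $A$, since $E(n)$ is Landweber exact. By naturality of $\kappa$ for the connecting map $\Phi(B)\to\Sigma\Phi(J)$, the map $\kappa_{\Phi(B)}$ would factor through $\Sigma^{2p}\Phi(E(n)_*)$. Then $\kappa_M$ would factor through an element of $\Ext^{2p}_A(M,L)$ with $L$ flat. That group vanishes, because $M$ has finite length and $A$ has depth $2p+1$. This contradicts $\kappa_M\ne0$.
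\end{proof}

\begin{rem}
For $n=2p+1$, we have $I^{s+1}\subseteq J\subseteq I^s$, where $I=\fa_NE(n)_*$ is generated by a regular sequence. Thus the missing spectrum would lie between two consecutive stages of an $I$-adic tower of the kind constructed in \cite{wu}.
\end{rem}

\section{Explicit examples in characteristic $p$}\label{s:explicit}

We write $\F=\F_p$. Koblitz's ring is
\[
Q=\F[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ x_1x_2+x_3x_4+x_5x_6).
\]
We recall the proof of the following known fact \cite{bo,zd}.

\begin{lem}\label{koblitz}
There is no commutative flat $\Z/p^2$-algebra $\tilde Q$ with $\tilde Q/p\cong Q$.
\end{lem}

\begin{proof}
Let $a_i=x_{2i-1}x_{2i}$, and consider the integral polynomial
\[
\Delta=\bigl((a_1+a_2+a_3)^p-a_1^p-a_2^p-a_3^p\bigr)/p.
\]
Lift the $x_i$ to $\tilde Q$. Then $x_i^p$ and $a_1+a_2+a_3$ lie in $p\tilde Q$. So $a_i^p$ and $(a_1+a_2+a_3)^p$ vanish. Hence $p\Delta=0$ in $\tilde Q$, and $\Delta=0$ in $Q$ by flatness.

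Grade $Q$ by $\Z^3$, giving $x_{2i-1}$ the $i$th basis vector as its degree and $x_{2i}$ the negative of it. The part of degree zero is
\[
\F[a_1,a_2,a_3]/(a_1^p,a_2^p,a_3^p,a_1+a_2+a_3)=\F[a_1,a_2]/(a_1^p,a_2^p).
\]
There the coefficient of $a_1a_2^{p-1}$ in $\Delta$ is $\pm1$, a contradiction.
\end{proof}

\subsection{A Cartan formula}
The algebra $\THH^*(\F,\F)$ is dual to the Hopf algebra $\pi_*(\F\wedge_{\F\wedge\F}\F)=\F[\sigma]$, in which $\sigma$ is primitive for degree reasons. So it is a divided power algebra, with basis $\gamma_j$ dual to $\sigma^j$. In particular, $\gamma_1^p=0$, and $\gamma_p\gamma_1^{p-1}$ is a non-zero multiple of $\gamma_{2p-1}$.

Let $x=(x_1,\dots,x_m)$, and let $\Sph[x]$ be the smash product of the free $\Sph$-algebras on the $x_i$. Then $\F[x]=\F\wedge\Sph[x]$. Smashing with $\Sph[x]$ extends each $\theta\in\THH^*(\F,\F)$ to $\F[x]$. So we have classes $\theta_M\in\Ext^*_{\F[x]}(M,M)$, multiplicative in $\theta$. In the same way, $\kappa_0$ acts on $\Z[x]$-modules.

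\begin{lem}\label{cartan}
For an $\F[x]$-module $M$ and an $\F[x']$-module $M'$, we have
\[
(\gamma_j)_{M\otimes M'}=\sum_{a+b=j}(\gamma_a)_M\otimes(\gamma_b)_{M'}
\]
as graded endomorphisms of the $\F[x,x']$-module $M\otimes_\F M'$.
\end{lem}

\begin{proof}
Let $\Theta=\F\wedge\F\wedge\F$, with the factors numbered $0,1,2$. We have $M\otimes M'=\F\wedge_{\F\wedge\F}(M\wedge M')$, where the smash product is over the factors $1$ and $2$, and the factor $0$ acts on the result. So the $\Theta$-linear endomorphisms of $\F$ act on $M\otimes M'$.

Let $\mu_{ij}\colon\Theta\to\F\wedge\F$ multiply the factors $i$ and $j$, with the factor $0$ going to the first place. For an $\F$-bimodule $L$, there are natural equivalences
\begin{align*}
\mu_{12}^*L\wedge_{\F\wedge\F}(M\wedge M')&\simeq L\wedge_\F(M\otimes M'),\\
\mu_{02}^*L\wedge_{\F\wedge\F}(M\wedge M')&\simeq(L\wedge_\F M)\otimes M',
\end{align*}
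and similarly for $\mu_{01}$. Hence $\mu_{12}^*\theta$, $\mu_{02}^*\theta$ and $\mu_{01}^*\theta$ act as $\theta_{M\otimes M'}$, $\theta_M\otimes1$ and $1\otimes\theta_{M'}$.

Write $\Theta=(\F\wedge\F)\wedge_\F(\F\wedge\F)$, amalgamated over the factor $0$. This shows that the algebra of $\Theta$-linear endomorphisms of $\F$ is dual to $\pi_*(\F\wedge_\Theta\F)=\F[\sigma_1,\sigma_2]$. Here $\sigma_i$ is primitive and comes from the factors $0$ and $i$. The maps $\mu_{12}$, $\mu_{02}$ and $\mu_{01}$ send $(\sigma_1,\sigma_2)$ to $(\sigma,\sigma)$, $(\sigma,0)$ and $(0,\sigma)$. So $\mu_{12}^*\gamma_j$ takes the value $1$ on each $\sigma_1^a\sigma_2^b$ with $a+b=j$, whereas $\mu_{02}^*\gamma_a\cdot\mu_{01}^*\gamma_b$ is dual to $\sigma_1^a\sigma_2^b$. The formula follows.
\end{proof}

From now on, let $m=6(2p-1)$. Regard $M=Q^{\otimes(2p-1)}$ as a cyclic module over $\F[x]=\F[x_1,\dots,x_m]$, and hence over $\Z[x]$.

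\begin{prop}\label{tensor}
The class $(\kappa_0)_M\in\Ext^{2p}_{\Z[x]}(M,M)$ is non-zero.
\end{prop}

\begin{proof}
Let $\gamma\in\THH^2(\F,\F)$ be the $k$-invariant of the bimodule $\F\wedge_\Z\F$. For a module $N$ over a polynomial ring over $\F$, it gives a cofibre sequence
\begin{equation}\label{change}
\Sigma N\lra\F\wedge_\Z N\lra N\xrightarrow{\ \gamma_N\ }\Sigma^2N.
\end{equation}
A retraction of the first map is adjoint to an extension of $N$ by $N$ over the integral polynomial ring, in which $p$ maps the quotient isomorphically to the submodule. This is a flat lift of $N$ to $\Z/p^2$. A lift of a cyclic module is cyclic, and hence a commutative ring. So $\gamma_Q\ne0$ by Lemma \ref{koblitz}. Thus $\gamma$ is a non-zero multiple of $\gamma_1$, and $(\gamma_1)_Q\ne0$.

By Lemma \ref{cartan}, the K\"unneth component of $(\gamma_{2p-1})_M$ in $\Ext^2(Q,Q)^{\otimes(2p-1)}$ is $(\gamma_1)_Q^{\otimes(2p-1)}$. So $(\gamma_p\gamma_1^{p-1})_M\ne0$.Suppose that $(\gamma_p)_M$ restricts to zero over $\Z[x]$. By adjunction and \eqref{change}, it is then of the form $g\circ(\gamma_1)_M$. This gives $(\gamma_p\gamma_1^{p-1})_M=g\circ(\gamma_1^p)_M=0$, a contradiction. So the restriction of $(\gamma_p)_M$ is non-zero.

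Finally, $\gamma_p|_\Z$ is a scalar multiple of the image of $\kappa_0$ in $\THH^{2p}(\Z,\F)\cong\F$. Smash this identity with $M$ over $\Z$ and compose with $\F\wedge_\Z M\to M$. We find that the restriction of $(\gamma_p)_M$ is a scalar multiple of $(\kappa_0)_M$.
\end{proof}

\begin{lem}\label{polynomial}
For any ring homomorphism $\Z[x]\to A$, we have $\kappa|_{\Z[x]}=u_1(\kappa_0\wedge\Sph[x])$.
\end{lem}

\begin{proof}
The two classes agree on $\Z$, by \eqref{u1}. Both restrict to zero on $\Sph[x]$. For the second class this is clear. For the first, the map $\Sph[x]\to A$ lifts to an $\Sph$-algebra map into the connective cover $r$ of $R$, because $r$ is commutative. So it lifts to a bimodule map into $A\wedge_rA$, and we apply \eqref{post}.

The difference of the two classes is therefore given by a $\Z[x]$-linear map $Y\to\Sigma^{2p}A$, where $Y$ is the cofibre of
\[
\Z\wedge\THH(\Sph[x])\lra\THH(\Z)\wedge\THH(\Sph[x])=\THH(\Z[x]).
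\]
The homotopy groups of $Y$ are torsion. The lowest one, after localizing at $p$, is $\Z[x]\otimes\THH_{2p-1}(\Z)$ in degree $2p-1$. As $A$ is $p$-local and torsion free, the group of such maps is
\[
\Ext^1_{\Z[x]}(\Z[x]\otimes\THH_{2p-1}(\Z),A)=\THH^{2p}(\Z,A).
\]
So the difference is detected on $\Z$, and hence is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
We have $n=m+2$. Map $\Z[x]$ to $A$ by $x_i\mapsto u_{i+1}$. Then $B=M\oplus u_1M$ as a $\Z[x]$-module. By Lemma \ref{polynomial}, the restriction of $\kappa_B$ to $\Z[x]$ is $u_1\cdot(\kappa_0)_B$. Its component from $M$ to $u_1M$ is $(\kappa_0)_M$, which is non-zero by Proposition \ref{tensor}. So $\kappa_B\ne0$, and Corollary \ref{criterion} applies.
\end{proof}

\subsection{Strictly associative realizations}
For $\Sph$-algebras, a single copy of $Q$ is enough, and the height does not have to grow with $p$.

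\begin{prop}\label{strict}
Let $p$ be odd, $B$ a commutative $Q$-algebra and $b\in B$. Assume that there is a $Q$-linear map $\ell\colon B\to Q$ with $\ell(b)=1$. Then there is no $\Sph$-algebra $T$ with $T_*=B[w^{\pm1}]$, $|w|=q$, admitting a map of ring spectra $BP\to T$ with $v_1\mapsto bw$.
\end{prop}

\begin{proof}
Let $\kappa\in\THH^{2p}(B,B)$ be the class associated to $T$. Write $\kappa|_\F=b'\gamma_p$, so that $\hat\kappa(\sigma^p)=b'$. Restricting to $\Z$ and using Lemma \ref{restrict}, we see that $b$ is an $\F$-multiple of $b'$. Hence $\ell(b')\in\F^\times$. The $Q$-linear composite
\[
\THH(Q)\xrightarrow{\ \sigma^{p-1}\ }\Sigma^{-q}\THH(Q)\lra\Sigma^{-q}\THH(B)\xrightarrow{\ \hat\kappa\ }\Sigma^2B\xrightarrow{\ \ell\ }\Sigma^2Q
\]
is a class in $\THH^2(Q,Q)$ which restricts to $\ell(b')\gamma_1$ on $\F$.

The group $\THH^2$ is the second Mac\,Lane cohomology group \cite{pw}, which classifies square zero extensions of associative rings. The extension $\Z/p^2\to\F$ corresponds to a non-zero multiple of $\gamma_1$. After rescaling, we therefore obtain an extension $0\to Q\to\tilde Q\to Q\to0$ in which $p$ is the element $1$ of the kernel. So $\tilde Q$ is an associative flat lift of $Q$ to $\Z/p^2$.

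Commutators in $\tilde Q$ lie in $p\tilde Q$, which is central. The commutative product $(xy+yx)/2$ has associator $[y,[x,z]]/4=0$. It makes $\tilde Q$ a commutative flat lift of $Q$, contrary to Lemma \ref{koblitz}.
\end{proof}

\begin{rem}
For $B=Q$ and $b=1$, the formal group law is that of $K(1)$, extended to $Q$. It is realized by the ring spectrum $K(1)\otimes_\F Q$, but by no $\Sph$-algebra. For $B=Q[u_1]/(u_1^2)$ and $b=u_1$, we obtain a quotient of the Lubin--Tate ring of height $8$. So the algebra structures of \cite{wu} do not extend from powers of regular ideals to arbitrary ideals, however large the prime.
\end{rem}

\end{document}
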